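\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{repmain}{Theorem \ref{main}}
\newtheorem*{repcrit}{Theorem \ref{criterion}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ct}{\mathcal{C}_{\mathrm{top}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ud}{\underline{d}}

\title{Failure of Primary Decomposition in the Knot Concordance Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

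\begin{document}

\begin{abstract}
The primary decomposition conjectures predict that knot concordance groups split as direct sums indexed by the irreducible factors of Alexander polynomials. We disprove both the left and the right conjecture, for the topological concordance group and for the smooth concordance group of topologically slice knots. Indeed, neither group is generated by knots whose Alexander polynomials have a bounded number of distinct irreducible factors. Our examples are winding number zero satellites, which we detect by isolating their companions in a pair of finite covers. We close with explicit examples.
\end{abstract}

\maketitle

\section{Introduction}

Two oriented knots in $S^3$ are \emph{concordant} when they are the two ends of an annulus embedded in $S^3\times[0,1]$. Under connected sum, concordance classes form an abelian group, denoted $\C$ if the annulus is required to be smooth and $\Ct$ if it need only be locally flat. The difference between the two categories is measured by the kernel $\T$ of $\C\to\Ct$, the group of topologically slice knots. None of these groups has been computed, and much of the work on them seeks a way to break them into smaller pieces.

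The natural candidate comes from the Alexander polynomial. Levine's algebraic concordance group, taken over $\Q$, is a direct sum indexed by irreducible polynomials \cite{Levine}; see \cite{Stoltzfus} for the integral theory. To formulate the geometric analogue, let a \emph{prime} be an irreducible $\lambda\in\Z[t^{\pm1}]$ with $\lambda(1)=\pm1$, considered up to units and up to replacing $\lambda$ with $\lambda^*(t)=\lambda(t^{-1})$. Let $\G$ be one of $\T$, $\C$, $\Ct$, and consider its subgroups
\begin{align*}
\G_\lambda&=\{[K]\in\G : \Delta_K \text{ has no prime factor other than }\lambda\},\\
\G^\lambda&=\{[K]\in\G : \Delta_K \text{ is coprime to }\lambda\},\\
\Delta&=\{[K]\in\G : \Delta_K=1\}.
\end{align*}
Inclusions and projections define homomorphisms
\[
\bigoplus_\lambda \G_\lambda/\Delta\xrightarrow{\ \Phi_L\ }\G/\Delta\xrightarrow{\ \Phi_R\ }\bigoplus_\lambda \G/\G^\lambda .
\]
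The left and right \emph{primary decomposition conjectures}, in the form given to them by Cha \cite[Section 1 and Appendix]{Cha}, read as follows.

\begin{conj}\label{pd}
For $\G=\T$ and $\G=\Ct$, the maps $\Phi_L$ and $\Phi_R$ are isomorphisms.
\end{conj}

There is a good deal of evidence in their favor. S.-G. Kim proved that Casson--Gordon obstructions split along coprime polynomials \cite{Kim}, and he and T. Kim did the same for metabelian $\rho$--invariants \cite{KimKim}. Cochran, Harvey and Leidy found a related structure at every level of the solvable filtration \cite{CHL}. In the smooth category, Hedden, Livingston and Ruberman showed that $\T/\Delta$ has infinite rank \cite{HLR}, and Cha verified both conjectures on a subgroup of $\T$ with infinitely many primary parts of infinite rank \cite{Cha}.

The closest work in the opposite direction is due to Livingston \cite{Livingston}, building on \cite{KimLivingston}. He found a topologically slice knot with Alexander polynomial $f_1f_2$, the factors being coprime, that is not smoothly concordant to any $K_1\#K_2$ with $\Delta_{K_i}$ a power of $f_i$. This rules out a strong form of splitting. It leaves Conjecture \ref{pd} open, since there the summands may involve primes which do not divide the polynomial of the knot being decomposed. We show that the conjecture is false, and that it stays false after tensoring with $\Q$ and after allowing any fixed number of primes in each summand.

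\begin{theorem}\label{main}
Let $\G$ be $\T$, $\C$ or $\Ct$. The cokernels of $\Phi_L$ and $\Phi_R$ have infinite rank. Moreover, for each $r\geq1$, the quotient of $\G$ by the subgroup generated by knots whose Alexander polynomials have at most $r$ distinct prime factors has infinite rank.
\end{theorem}

This follows from a criterion for satellite operators. Call a complex number an \emph{Alexander root} if it is a zero of some $f\in\Z[t^{\pm1}]$ with $f(1)=1$. Call a tuple $(\lambda_1,\dots,\lambda_n)$ of $n\geq2$ distinct primes \emph{non-resonant} if no $\lambda_k$ is an associate of $\lambda_k^*$, and no product
\[
\alpha_i\alpha_{i+1}\cdots\alpha_j\qquad(i<j,\ \ \alpha_k\text{ a zero of }\lambda_k\lambda_k^*)
\]
is equal to $1$ or to an Alexander root. A \emph{mixed} pattern for the tuple consists of a connected sum of $n$ slice knots, one for each prime, together with an axis representing an iterated commutator of generators of their Alexander modules. See Definition \ref{def:mixed}. Let $\Wh$ denote the untwisted, positively clasped Whitehead double.

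\begin{theorem}\label{criterion}
Let $P$ be a mixed pattern for a non-resonant tuple $(\lambda_1,\dots,\lambda_n)$.
\begin{enumerate}
\item[(a)] The image of $P$ generates a subgroup of infinite rank in $\Ct/(\Ct^{\lambda_1}+\dots+\Ct^{\lambda_n})$.
\item[(b)] The knot $P(\Wh(T_{2,11}))$ is topologically slice and has infinite order in the group $\C/(\C^{\lambda_1}+\dots+\C^{\lambda_n})$.
\end{enumerate}
\end{theorem}

All of these knots are algebraically slice, so the failure is unrelated to the integrality questions of \cite{Stoltzfus}.

Our starting point is the method by which Hedden and Pinz\'on-Caicedo proved that many satellite operators have infinite rank \cite{HP}, extending \cite{HK}. They detach a companion from a cover of its satellite by a handle framed by the companion torus. They also show that when the lifted axis has negative self-linking, a negative definite cobordism exposes a positive surgery on the companion and erases its other copies. A suitable torus knot then overwhelms everything that does not depend on the companion.

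In our problem the last step is not available as it stands, because the knots in a hypothetical decomposition are chosen \emph{after} the companion. We therefore cancel them geometrically. We construct two finite covers of a slice disk exterior which agree over every summand that misses some $\lambda_k$, but which differ over the companions. Gluing the covers together leaves a $4$--manifold bounded only by covers of surgeries on the companions. We have no control over the $2$--torsion of this manifold, so in place of the instanton obstruction of \cite{HP} we use the correction terms of Behrens and Golla \cite{BG}.

Several other ingredients have earlier sources. Satellites along curves deep in the knot group go back to \cite{COT2}, and are combined with string links and multivariable polynomials in \cite{Burke}. The use of unipotent representations follows Dwyer's description of Massey products \cite{Dwyer}. The control of $p$--group covers is that of Casson and Gordon \cite{CG}. Stacking many fundamental domains of an infinite cyclic cover is an idea of Taubes \cite{Taubes}, used with correction terms in \cite{LR}.

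Our results concern surjectivity, and say nothing about the other half of Conjecture \ref{pd}.

\begin{question}
Is $\Phi_L$ injective? Is $\Phi_R$?
\end{question}

It would also be good to have a smooth statement as strong as Theorem \ref{criterion}(a). This may call for a Chern--Simons version of Section \ref{sec:obstruction}.

\begin{question}
For a fixed non-resonant tuple, does $\T/(\T^{\lambda_1}+\dots+\T^{\lambda_n})$ have infinite rank?
\end{question}

\textbf{Outline:} Section \ref{sec:topology} defines mixed patterns and builds the covers and cobordisms that we need. Section \ref{sec:obstruction} recalls twisted correction terms and derives an obstruction from them. Section \ref{sec:proof} combines the two to prove Theorems \ref{main} and \ref{criterion}. Section \ref{sec:examples} works out the simplest examples.

\section{Topological Background and the Main Constructions}\label{sec:topology}

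Manifolds are oriented and need not be connected. For a knot $K$ we write $E(K)$ for its exterior, $M(K)$ for its zero surgery, $M_p(K)$ for the $p$--fold cyclic cover of $M(K)$, and $A(K)$ for its Alexander module over $\Q[t^{\pm1}]$. If $\sigma_K$ is the Tristram--Levine signature function, we set
\[
\sigma_p(K)=\sum_{j=1}^{p-1}\sigma_K(e^{2\pi ij/p}).
\]
For a space $Y$ with a map to $S^1$, the induced infinite cyclic cover is $Y_\infty$.

A \emph{pattern} $P=(R,\eta)$ is a knot $R\subset S^3$ together with a disjoint unknot $\eta$, its \emph{axis}. The satellite $P(J)$ is the image of $R$ after a neighborhood of $\eta$ is replaced by $E(J)$, with the meridian and longitude of $J$ glued to the zero-framed longitude and the meridian of $\eta$, respectively. If the winding number $lk(R,\eta)$ is zero, then collapsing $E(J)$ back to a solid torus identifies the Alexander module and Blanchfield form of $P(J)$ with those of $R$ \cite{LM}.

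\begin{definition}\label{def:mixed}
A pattern $(R,\eta)$ is \emph{mixed} for $(\lambda_1,\dots,\lambda_n)$ if $R=R_1\#\cdots\#R_n$, where $R_k$ is smoothly slice with Alexander polynomial $\lambda_k\lambda_k^*$, and $\eta$ is freely homotopic in $E(R)$ to
\[
[a_1,[a_2,\dots,[a_{n-1},a_n]\dots]],
\]
where $a_k$ is an element of the commutator subgroup of $\pi_1E(R_k)\subset\pi_1E(R)$ whose class generates $A(R_k)$.
\end{definition}

A mixed pattern has winding number zero, and its reversed mirror image is again mixed. We first check that there are plenty of them.

\begin{lemma}\label{exist}
Every non-resonant tuple has a mixed pattern. There is an infinite sequence of distinct primes in which every block of two or more consecutive terms is non-resonant.
\end{lemma}

\begin{proof}
There is a ribbon knot $R_k$ with polynomial $\lambda_k\lambda_k^*$ \cite{Terasaka}. Since $\lambda_k$ and $\lambda_k^*$ are coprime irreducibles, $A(R_k)$ is cyclic, so we can choose $a_k$. Represent the commutator by an embedded curve in $E(R)$, and change crossings of this curve with itself until it is unknotted in $S^3$.

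For the second claim, put $\nu_m=mt-(m+1)$ and $h_m=\log(1+1/m)$ for $m\geq1$. By Gauss's lemma, a positive fraction in lowest terms is an Alexander root exactly when its numerator and denominator differ by one. So the positive rationals to be avoided are those with logarithm in $H=\{0,\pm h_1,\pm h_2,\dots\}$. The distance from $\pm h_m$ to the rest of $H$ is $h_m-h_{m+1}$. Choose $m_1<m_2<\cdots$ so that
\[
2h_{m_{k+1}}<h_{m_k}-h_{m_k+1}\qquad\text{for all }k.
\]
In particular $h_{m_{k+1}}<h_{m_k}/2$. For $i<j$, any sum $\pm h_{m_{i+1}}\pm\dots\pm h_{m_j}$ is therefore non-zero, with absolute value less than $2h_{m_{i+1}}$. Adding $\pm h_{m_i}$ to it gives a number outside $H$. Hence $\nu_{m_1},\nu_{m_2},\dots$ is the desired sequence.
\end{proof}

We will use the following standard facts. The last is the argument of \cite[Lemma 4]{CG}.

\begin{lemma}\label{circle}
Let $Y$ be a compact connected manifold with an epimorphism $\phi:\pi_1Y\to\Z$.
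\begin{enumerate}
\item If $Y$ has the integral homology of a circle, then $H_*(Y_\infty;\F)$ is finite dimensional for every field $\F$.
\item Suppose that $Y$ has the integral homology of a circle. Let $B$ be a finite dimensional $\Q$--vector space with an automorphism $t$, viewed as a local system through $\phi$. If no eigenvalue of $t$ is $1$ or an Alexander root, then $H^*(Y;B)=0$.
\item Suppose that $H_*(Y_\infty;\F_p)$ is finite dimensional. If $Y'\to Y$ is a finite cover on whose fiber $\ker\phi$ acts through a $p$--group, then $H_*(Y';\Q(t))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a homology circle and $k\geq1$, the Wang sequence shows that $t-1$ is onto on the finitely generated $\Z[t^{\pm1}]$--module $H_k(Y_\infty;\Z)$. By Nakayama's lemma this module is annihilated by some $f$ with $f(1)=1$. Such an $f$ is non-zero over every field, which gives (1). It also shows that each eigenvalue of $t$ on $H_*(Y_\infty;\Q)$ is $1$ or an Alexander root. Thus $t-1$ is invertible on $H^*(Y_\infty;B)=\operatorname{Hom}(H_*(Y_\infty;\Q),B)$, and the Wang sequence gives (2).

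For (3), a representation of a $p$--group over $\F_p$ has a filtration with trivial quotients. Applied to the permutation representation on the fiber, this shows that $H_*(Y'_\infty;\F_p)$ is finite dimensional. So the finite free $\Z[t^{\pm1}]$--complex computing the homology of $Y'_\infty$ is acyclic over $\F_p(t)$. The rank of a matrix can only drop on reduction modulo $p$, so the complex is acyclic over $\Q(t)$ too.
\end{proof}

Suppose that the boundary of a $4$--manifold $W$ contains a copy of $E(J)$. To \emph{detach} $E(J)$, glue $S^1\times D^2\times[-1,1]$ to $W$ along a bicollar $\partial E(J)\times[-1,1]\subset\partial W$, sending $\partial D^2$ to the longitude of $J$. This is the torus-framed $2$--handle of \cite[Section 2]{HP}, taken with slope zero, followed by a $3$--handle along the resulting reducing sphere. Its effect on the boundary is to replace $E(J)$ by a solid torus and to create a new component $M(J)$. Its effect on the fundamental group is to kill the longitude of $J$.

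For the next two propositions we fix a non-resonant tuple $(\lambda_1,\dots,\lambda_n)$, mixed patterns $P_1,\dots,P_c$ for it, arbitrary knots $J_1,\dots,J_c$, and knots $K_1,\dots,K_n$ with $\Delta_{K_k}$ coprime to $\lambda_k$. We assume that
\begin{equation}\label{relation}
L=P_1(J_1)\#\cdots\#P_c(J_c)\#K_1\#\cdots\#K_n
\end{equation}
bounds a locally flat disk in $B^4$. Its exterior $W$ is a homology circle with boundary $M(L)$. Let $\phi:\pi_1W\to\Z$ be the abelianization, and let $\mu\in\pi_1W$ be a meridian.

Detach $E(J_1),\dots,E(J_c)$ from $W$ to obtain $V_0$. Besides the $M(J_i)$, its boundary has one component $M(L_0)$. Here $L_0$ is the connected sum of the knots $K_k$ and of the $n$ slice knots belonging to each pattern. We refer to these summands as the \emph{pieces}. Since $n\geq2$, the Alexander polynomial of each piece is coprime to some $\lambda_k$, and hence, by symmetry, to $\lambda_k\lambda_k^*$. The manifold $M(L_0)$ is the union of the exteriors of the pieces with the product of a planar surface and a meridional circle.

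Next we define a group. Let $A_k$ be the summand of $H_1(W_\infty;\Q)$ annihilated by a power of $\lambda_k\lambda_k^*$. For $0\leq i<j\leq n$ put
\[
A_{ij}=A_{i+1}\otimes_\Q\cdots\otimes_\Q A_j,
\]
with $t$ acting on all factors at once. Let $N$ be the group of upper unitriangular matrices, with rows and columns indexed by $0,\dots,n$, whose $(i,j)$ entry lies in $A_{ij}$. The product is
\begin{equation}\label{product}
(xy)_{ij}=x_{ij}+y_{ij}+\sum_{i<l<j}x_{il}\otimes y_{lj}.
\end{equation}
Then $N$ is nilpotent, $t$ acts on it by an automorphism, and we may form $N\rtimes\Z$ with $\Z=\langle t\rangle$. Let $B=A_{0n}$ be the central subgroup of $N$ given by the corner entry. For $1\leq k\leq n$, let $N_k$ be the block diagonal subgroup, defined by $x_{ij}=0$ whenever $i<k\leq j$.

Note that $t-1$ is invertible on every $A_{ij}$. By non-resonance, Lemma \ref{circle}(2) applies to $A_{ij}$ whenever $j-i\geq2$.

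\begin{prop}\label{rep}
There is a homomorphism $\rho:\pi_1V_0\to N\rtimes\Z$ lifting $\phi$ with the following properties, each up to conjugacy.
\begin{enumerate}
\item If $S$ is a piece with $\Delta_S$ coprime to $\lambda_k$, then $\rho(\pi_1E(S))\subset N_k\rtimes\Z$, and $\rho$ kills the longitude of $S$.
\item For each $i$, the group $\rho(\pi_1M(J_i))$ is generated by a non-zero element of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N^{(d)}\subset N$ consist of the matrices with $x_{ij}=0$ for $0<j-i<d$. Then $N/N^{(2)}=A_1\oplus\dots\oplus A_n$. Send $g\in\pi_1W$ to $x\,t^{\phi(g)}$, where $x$ is the projection to $N/N^{(2)}$ of the class of $g\mu^{-\phi(g)}$ in $H_1(W_\infty;\Q)$. This defines a homomorphism to $(N/N^{(2)})\rtimes\Z$ taking $\mu$ to $t$.

Suppose it has been lifted to $(N/N^{(d)})\rtimes\Z$ for some $d\geq2$, still taking $\mu$ to $t$. The kernel at the next stage is $\bigoplus_{j-i=d}A_{ij}$, on which $\pi_1W$ acts through $\phi$. The obstruction to lifting further lies in the second cohomology of $\pi_1W$ with these coefficients. This injects into the second cohomology of $W$, which is zero by Lemma \ref{circle}(2). A lift takes $\mu$ to $zt$ with $z$ in the kernel. Conjugating by an element $w$ of the kernel changes $z$ to $z+(1-t)w$, so we may take $z=0$. By induction we obtain $\rho:\pi_1W\to N\rtimes\Z$ with $\rho(\mu)=t$.

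As the winding numbers are zero, $\rho$ maps $\pi_1E(J_i)$ into $N$. Every nilpotent quotient of a knot group is cyclic, generated by the meridian. Hence $\rho$ kills the longitude of $J_i$ and descends to $\pi_1V_0$.

To prove (1), base $\pi_1E(S)$ so that its meridian is $\mu$, and write $\rho(g)=x(g)t^{\phi(g)}$ on this group. We show by induction on $j-i$ that $x(g)_{ij}=0$ whenever $i<k\leq j$. The entry $(k-1,k)$ is given by a module homomorphism $A(S)\to A_k$, which is zero by coprimality. Suppose that $j-i\geq2$. In each term of the sum in \eqref{product}, one of the two factors vanishes by induction. So $g\mapsto x(g)_{ij}$ is a $1$--cocycle with values in $A_{ij}$. By Lemma \ref{circle}(2), applied to $E(S)$, it has the form $(t^{\phi(g)}-1)w$. Evaluating at $\mu$ gives $w=0$, which completes the induction. Finally, the longitude of $S$ commutes with $\mu$. Its image is thus an element of $N$ fixed by $t$, and so is trivial.

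To prove (2), let $R_k$, $a_k$ and $\eta$ be the data of the pattern $P_i$. Represent $a_k$ by a loop missing all the axes, so that it lies in both $M(L)$ and $M(L_0)$. It generates the submodule $A(R_k)\neq0$ of $A(L)\cong A(L_0)$, on which the Blanchfield form is non-singular. On the other hand, the Blanchfield form vanishes on the kernel of $A(L)\to H_1(W_\infty;\Q)$ \cite[Theorem 4.4]{COT1}. So the image $u_k$ of $a_k$ is non-zero. It is annihilated by $\lambda_k\lambda_k^*$, and therefore lies in $A_k$.

Thus, modulo $N^{(2)}$, the matrix $\rho(a_k)$ has the single off-diagonal entry $u_k$, in position $(k-1,k)$. An $n$--fold commutator in $N$ depends only on the classes of its arguments modulo $N^{(2)}$. It follows that $\rho(\eta)$ is conjugate to $u_1\otimes\dots\otimes u_n\in B$, which is non-zero. The meridian of $J_i$ is freely homotopic to $\eta$ in $V_0$, and (2) follows.
\end{proof}

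We now use $\rho$ to eliminate the pieces. Say that a compact $4$--manifold $X$ is \emph{cyclically isotropic} if it has a map to $S^1$, constant near $\partial X$, for which the intersection form on $H_2(X_\infty;\Q)$ is identically zero.

\begin{prop}\label{cancel}
For all but finitely many prime numbers $p$, there are an integer $e>0$ and a cyclically isotropic $4$--manifold $X$ with
\[
\partial X=\coprod_{i=1}^c\Big(e\,M_p(J_i)\ \sqcup\ ep\,\big({-M(J_i)}\big)\Big)
\qquad\text{and}\qquad
\sign X=e\sum_{i=1}^c\sigma_p(J_i).
\]
If the slice disk for $L$ is smooth, then so is $X$.
\end{prop}

Here a multiple of a manifold means a disjoint union of copies of it.

\begin{proof}
Detach the exteriors of all the pieces from $V_0$, and call the result $V$. By Proposition \ref{rep}(1), $\rho$ descends to $\pi_1V$. The boundary of $V$ consists of the $M(J_i)$, the zero surgeries $M(S)$ on the pieces, and one copy of $S^1\times S^2$. We treat the last as the zero surgery on an additional, unknotted piece. Its group maps to $\langle t\rangle$.

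\emph{Two covers.} Choose bases for the $A_k$. Since $\pi_1V$ is finitely generated, there is an integer $b>0$ such that the matrices of $t^{\pm1}$ and the coordinates of all values of $\rho$ lie in $\Z[1/b]$. For $p\nmid b$ we can reduce modulo $p$. This gives finite $p$--groups $\bar N$, $\bar N_k$, $\bar B$ and a homomorphism $\pi_1V\to\bar N\rtimes\Z$. After discarding finitely many more $p$, the elements in Proposition \ref{rep}(2) remain non-zero in $\bar B$.

The group $\bar N\rtimes\Z$ acts on the sets $\Omega'=\bar N$ and $\Omega''=(\bar N/\bar B)\times\bar B$ by
\[
xt^m\cdot y=x\,t^m(y),\qquad xt^m\cdot(y\bar B,z)=\big(x\,t^m(y)\bar B,\ t^m(z)\big).
\]
Let $V'$ and $V''$ be the corresponding covers of $V$. Both have degree $|\bar N|$, which we write as $ep$. The subgroup $\bar B$ acts freely on $\Omega'$ and trivially on $\Omega''$. So the preimage of $M(J_i)$ is $e\,M_p(J_i)$ in $V'$, and is $ep\,M(J_i)$ in $V''$.

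We claim that the two covers are isomorphic over each $M(S)$. Let $r_k:\bar N\to\bar N_k$ set the entries with $i<k\leq j$ to zero. This is a $t$--equivariant retraction of groups, and it kills $\bar B$. Define
\[
\theta_k:\Omega'\to\Omega'',\qquad\theta_k(y)=\Big(y\bar B,\ \big(r_k(y)^{-1}y\big)_{0n}\Big).
\]
Multiplying $y$ by $z\in\bar B$ adds $z$ to the second coordinate, so $\theta_k$ is a bijection. It commutes with $t$. Multiplying $y$ on the left by an element of $\bar N_k$ does not change $r_k(y)^{-1}y$. Hence $\theta_k$ is equivariant for $\bar N_k\rtimes\Z$, and the claim follows from Proposition \ref{rep}(1).

Form $X=V'\cup-V''$ by gluing along the preimages of all the $M(S)$ with these isomorphisms. Then $\partial X$ is as stated.

\emph{The intersection form.} Since $\phi$ vanishes on each $M(J_i)$, it is induced by a map $V\to S^1$ that is constant near these components. This map pulls back to $X$. In this paragraph and the next, homology has coefficients in $\Q(t)$. The kernel of $\phi$ acts on both $\Omega'$ and $\Omega''$ through the $p$--group $\bar N$. By parts (1) and (3) of Lemma \ref{circle}, the preimages of $W$ and of each $E(S)$ are acyclic in either cover. So are the preimages of the tori $\partial E(S)$ and of the solid tori used to detach the pieces, by part (3). Hence the preimages of the $M(S)$ are acyclic too. Mayer--Vietoris now gives
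\[
H_2(X)\cong H_2(V_0')\oplus H_2(V_0'')\cong H_2(V_0',W')\oplus H_2(V_0'',W''),
\]
where primes denote preimages.

By excision, the right side is spanned by the lifts of the meridional disks of the solid tori used to detach the $E(J_i)$. The covers of $E(J_i)$ are abelian, so each such disk is capped off by a lift of a Seifert surface for $J_i$. The resulting closed surface lies in $\partial X$. Thus $H_2(\partial X)\to H_2(X)$ is onto.

It follows that for each $x\in H_2(X_\infty;\Q)$ there is a non-zero $f\in\Q[t^{\pm1}]$ such that $fx$ comes from the boundary. For any $y\in H_2(X_\infty;\Q)$ we then have
\[
f(t)\sum_m(x\cdot t^my)\,t^m=\sum_m(fx\cdot t^my)\,t^m=0
\]
in the domain $\Q[t^{\pm1}]$. So $x\cdot y=0$, and $X$ is cyclically isotropic.

\emph{The signature.} Choose a compact $4$--manifold $Z_i$ bounded by $M(J_i)$ over which the abelianization of $\pi_1M(J_i)$ extends. Let $\widetilde Z_i$ be its $p$--fold cyclic cover. It is classical that $\sign\widetilde Z_i-p\sign Z_i=\sigma_p(J_i)$ \cite{Viro,CG}. Cap off $X$ with $e$ copies of $-\widetilde Z_i$ and $ep$ copies of $Z_i$, for each $i$. The result is a finite cover of the double of $V\cup\coprod_i-Z_i$. The signature of closed topological manifolds is multiplicative under finite covers \cite{Schafer}, so this cover has signature zero. Novikov additivity gives the formula for $\sign X$.
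\end{proof}

When $J_i$ is topologically slice, the signature of $X$ carries no information, and we need a smooth distinction between $M_p(J_i)$ and $p$ copies of $M(J_i)$. For Whitehead doubles it is supplied by the mechanism of \cite{HK,HP}. The axis acquires negative self-linking in the cover, and this exposes a positive surgery on the companion.

\begin{prop}\label{whitehead}
Suppose that $J$ can be unknotted by changing positive crossings, and let $p\geq3$ be odd. There is a smooth cobordism from $M_p(\Wh(J))$ to the connected sum of $S^1\times S^2$ with $(p-1)/2$ copies of $S^3_{1/2}(J)$. It consists of $2$--handles attached along null-homologous curves with linking matrix $-I$.
\end{prop}

\begin{proof}
The components of the Whitehead link can be exchanged by an isotopy. So $M(\Wh(J))$ is obtained from $S^1\times S^2$ by putting $E(J)$ in place of a neighborhood of a curve $\gamma$, which is the positively clasped Whitehead curve in a solid torus $S^1\times D^2\subset S^1\times S^2$. The usual diagram of $\gamma$ in the annulus has two crossings, both positive. Its zero framing is therefore the blackboard framing with $-2$ twists added.

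In the $p$--fold cover, $\gamma$ lifts to a cyclic chain $\gamma_0,\dots,\gamma_{p-1}$, in which each component clasps its two neighbors and has no crossings with itself. Thus each $\gamma_j$ is an unknot, and its lifted framing is $-2$. The manifold $M_p(\Wh(J))$ has a copy of $E(J)$ in place of each $\gamma_j$, with the meridian $\mu_J$ glued to this framing and the longitude $\ell_J$ glued to the meridian of $\gamma_j$.

Changing a positive crossing of $J$ is effected by a $(-1)$--framed $2$--handle along a crossing circle that is null-homologous in $E(J)$; see \cite{CochranGompf} or \cite[Lemma 3.5]{HK}. These circles are pairwise unlinked, and the surgeries preserve $\mu_J$ and $\ell_J$. Unknot $J$ in this way for every even $j$, which restores the neighborhoods of those $\gamma_j$.

The remaining $(p-1)/2$ curves $\gamma_1,\gamma_3,\dots,\gamma_{p-2}$ are unknots in disjoint balls. On each of them, the longitude that bounds a disk is glued to $\mu_J+2\ell_J$. Each therefore contributes a connected summand $S^3_{1/2}(J)$.
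\end{proof}

\section{Correction Term Obstruction to Splitting}\label{sec:obstruction}

In this section we constrain the boundary of a cyclically isotropic $4$--manifold. The $3$--manifolds involved have positive first Betti number, and one of them is entirely unknown. We therefore use the twisted correction term $\ud(Y,\mathfrak t)\in\Q$ of Behrens and Golla, taken over $\F_2$. It is defined for every closed connected $3$--manifold $Y$ with a spin$^c$ structure $\mathfrak t$ whose first Chern class is torsion. Set
\[
\delta(Y,\mathfrak t)=4\,\ud(Y,\mathfrak t)+2b_1(Y).
\]

\begin{theorem}[Behrens--Golla {\cite[Proposition 3.7, Example 3.9, Theorem 4.1]{BG}}]\label{bg}
The invariant $\delta$ has the following properties.
\begin{enumerate}
\item It is additive under connected sum, and equals $4d$ on rational homology spheres.
\item For the torsion spin$^c$ structure $\mathfrak t$ on $M(K)$, we have $\delta(M(K),\mathfrak t)=4d(S^3_{-1}(K))$.
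\item Let $(Z,\mathfrak s)$ be a smooth, connected, negative semidefinite spin$^c$ cobordism from $(Y,\mathfrak t)$ to $(Y',\mathfrak t')$, with $\mathfrak t$ and $\mathfrak t'$ torsion. If $H_1(Y;\Q)\to H_1(Z;\Q)$ is injective, then
\[
c_1(\mathfrak s)^2+b_2^-(Z)\leq\delta(Y',\mathfrak t')-\delta(Y,\mathfrak t).
\]
\end{enumerate}
\end{theorem}

Let $\delta(Y)$ be the maximum of $\delta(Y,\mathfrak t)$ over the finitely many torsion spin$^c$ structures. If $Y$ is disconnected, let $\delta(Y)$ be the sum of the values on its components.

We combine Theorem \ref{bg} with a result of Owens and Strle \cite[Theorem 1]{OwensStrle}, which implies that every definite integral lattice of rank $m$, unimodular or not, has a characteristic covector $\xi$ with $|\xi^2|\leq m$.

\begin{cor}\label{filling}
If $Z$ is a compact, smooth, negative semidefinite $4$--manifold, then $\delta(\partial Z)\geq0$.
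\end{cor}

\begin{proof}
Discard any closed components, and attach $1$--handles to join the boundary components by connected sum. This preserves semidefiniteness and $\delta(\partial Z)$. So we may assume that $Z$ and $\partial Z$ are connected.

Take $\xi$ as above for the quotient of $H_2(Z;\Z)$ by the radical of the intersection form, and regard it as a homomorphism $H_2(Z;\Z)\to\Z$. It agrees modulo $2$ with the first Chern class of any spin$^c$ structure. Since $H^2(Z;\Z)\to\operatorname{Hom}(H_2(Z;\Z),\Z)$ is onto, there is a spin$^c$ structure $\mathfrak s$ whose first Chern class evaluates as $\xi$. The image of $H_2(\partial Z;\Z)$ lies in the radical, so $\mathfrak s$ is torsion on $\partial Z$. Moreover $c_1(\mathfrak s)^2+b_2^-(Z)\geq0$. Now remove a ball from $Z$ and apply Theorem \ref{bg}(3) with $Y=S^3$.
\end{proof}

A cyclically isotropic manifold may well be indefinite. Nevertheless, its boundary obeys the same inequality.

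\begin{cor}\label{periodic}
If $X$ is cyclically isotropic, then $\sign X=0$. If $X$ is also smooth, then $\delta(\partial X)\geq0$.
\end{cor}

\begin{proof}
Make the map $X\to S^1$ transverse to a point other than the image of $\partial X$. In the topological case this uses \cite[Section 9.5]{FQ}. The preimage is a closed $3$--manifold $Y$ in the interior of $X$. Let $X_m\subset X_\infty$ be the union of $m$ consecutive copies of $X$ cut open along $Y$. Since it lies in $X_\infty$, its intersection form is zero. Novikov additivity gives $\sign X=\sign X_1=0$.

The boundary of $X_m$ is $m\,\partial X\sqcup Y\sqcup-Y$. In the smooth case, Corollary \ref{filling} gives
\[
m\,\delta(\partial X)+\delta(Y)+\delta(-Y)\geq0.
\]
This holds for every $m$, so $\delta(\partial X)\geq0$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We now apply the obstruction of Section \ref{sec:obstruction} to the manifolds built in Section \ref{sec:topology}, beginning with the criterion.

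\begin{repcrit}
Let $P$ be a mixed pattern for a non-resonant tuple $(\lambda_1,\dots,\lambda_n)$.
\begin{enumerate}
\item[(a)] The image of $P$ generates a subgroup of infinite rank in $\Ct/(\Ct^{\lambda_1}+\dots+\Ct^{\lambda_n})$.
\item[(b)] The knot $P(\Wh(T_{2,11}))$ is topologically slice and has infinite order in the group $\C/(\C^{\lambda_1}+\dots+\C^{\lambda_n})$.
\end{enumerate}
\end{repcrit}

\begin{proof}
(a) Let $\rho_0(J)$ be the average of $\sigma_J$ over the unit circle. Since $\sigma_J$ is a step function, $\sigma_p(J)/p$ tends to $\rho_0(J)$ as $p\to\infty$. By \cite[Proposition 2.6]{COT2}, there are knots $Q_1,Q_2,\dots$ for which the numbers $\rho_0(Q_j)$ are linearly independent over $\Z$.

Suppose that a finite sum $\sum_jc_j[P(Q_j)]$ lies in $\sum_k\Ct^{\lambda_k}$. The inverse of $P(Q_j)$ is a satellite with a mixed pattern, whose companion is a mirror image of $Q_j$. So we obtain a topologically slice knot of the form \eqref{relation} with
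\[
\sum_i\rho_0(J_i)=\sum_jc_j\,\rho_0(Q_j).
\]
Proposition \ref{cancel} and Corollary \ref{periodic} show that $\sum_i\sigma_p(J_i)=0$ for all large prime numbers $p$. Dividing by $p$ and passing to the limit gives $\sum_jc_j\rho_0(Q_j)=0$. Hence every $c_j$ is zero.

(b) Write $D=\Wh(T_{2,11})$. It has Alexander polynomial one, so it is topologically slice \cite[Section 11.7]{FQ}. Therefore $P(D)$ is topologically concordant to the slice knot $R_1\#\cdots\#R_n$.

Suppose that $c\,[P(D)]\in\sum_k\C^{\lambda_k}$ for some $c>0$. Then a knot of the form \eqref{relation}, with every $J_i=D$, is smoothly slice. Proposition \ref{cancel} and Corollary \ref{periodic} give
\begin{equation}\label{ineq}
\delta(M_p(D))+p\,\delta(-M(D))\geq0
\end{equation}
for all large prime numbers $p$. We estimate the two terms.

A knot of genus one satisfies $d(S^3_1(D))\geq-2$ \cite[Theorem 2.3]{Rasmussen}. Applying Theorem \ref{bg}(2) to the mirror image of $D$, we find
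\[
\delta(-M(D))=-4\,d(S^3_1(D))\leq8.
\]

For the first term we use the cobordism of Proposition \ref{whitehead} with $J=T_{2,11}$. It is negative semidefinite, and the inclusion of $M_p(D)$ induces an isomorphism on $H_1$. Its second homology is the direct sum of $H_2(M_p(D))$, which is the radical, and a lattice with form $-I$. Any torsion spin$^c$ structure on $M_p(D)$ extends to one whose first Chern class evaluates to $1$ on each standard basis vector of this lattice. The extension is torsion on the other end, and it satisfies $c_1^2+b_2^-=0$.

Now $\delta(S^1\times S^2)=0$ by Theorem \ref{bg}(2). Also
\[
d(S^3_{1/2}(T_{2,11}))=d(S^3_1(T_{2,11}))=-6,
\]
by \cite[Proposition 1.6]{NiWu} and \cite[Corollary 1.5]{OS}. Parts (1) and (3) of Theorem \ref{bg} therefore give
\[
\delta(M_p(D))\leq\frac{p-1}{2}\cdot4\cdot(-6)=-12(p-1).
\]
The left side of \eqref{ineq} is thus at most $12-4p$. This is negative for $p\geq5$, a contradiction.
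\end{proof}

\begin{repmain}
Let $\G$ be $\T$, $\C$ or $\Ct$. The cokernels of $\Phi_L$ and $\Phi_R$ have infinite rank. Moreover, for each $r\geq1$, the quotient of $\G$ by the subgroup generated by knots whose Alexander polynomials have at most $r$ distinct prime factors has infinite rank.
\end{repmain}

\begin{proof}
Fix $r\geq1$, and let $\G_{\leq r}$ be the subgroup in the statement. Divide the sequence of Lemma \ref{exist} into disjoint blocks $I_1,I_2,\dots$ of $r+1$ consecutive primes, and put
\[
\mathcal H_j=\sum_{\lambda\in I_j}\G^\lambda.
\]
By Theorem \ref{criterion}, for each $j$ there is a satellite $F_j$, with a mixed pattern for $I_j$, whose class has infinite order in $\G/\mathcal H_j$. Here we use part (a) for $\Ct$, and part (b) for $\C$ and $\T$, noting that $\T^\lambda\subset\C^\lambda$.

The prime factors of $\Delta_{F_i}$ all lie in $I_i$, so $[F_i]\in\mathcal H_j$ whenever $i\neq j$. A polynomial with at most $r$ distinct prime factors misses some member of $I_j$, so $\G_{\leq r}\subset\mathcal H_j$ as well. If $\sum_ic_i[F_i]$ lies in $\G_{\leq r}$, it follows that $c_j[F_j]\in\mathcal H_j$, and hence $c_j=0$, for every $j$. Thus $\G/\G_{\leq r}$ has infinite rank. For $r=1$ this quotient is the cokernel of $\Phi_L$.

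For $\Phi_R$, take $r=1$ and write $I_j=(\lambda_j,\lambda_j')$. Consider the homomorphism
\[
\bigoplus_\lambda\G/\G^\lambda\longrightarrow\bigoplus_j\G/\mathcal H_j,\qquad(x_\lambda)_\lambda\longmapsto(x_{\lambda_j}-x_{\lambda_j'})_j.
\]
It vanishes on the image of $\Phi_R$, and it is onto because the blocks are disjoint. Every summand of the target has positive rank, so the cokernel of $\Phi_R$ has infinite rank.
\end{proof}

\section{Examples}\label{sec:examples}

We finish by making the criterion explicit for linear primes.

\subsection{Checking non-resonance}
Consider $\nu_m=mt-(m+1)$ and $\nu_l$, with $1\leq m<l$. A positive rational $\gamma\neq1$ is an Alexander root exactly when $1/(\gamma-1)$ is an integer. Up to inversion there are two products to test,
\[
\gamma=\frac{(m+1)(l+1)}{ml}\qquad\text{and}\qquad\gamma=\frac{(m+1)\,l}{m\,(l+1)}.
\]
For these, $1/(\gamma-1)$ equals
\[
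m-\frac{m(m+1)}{m+l+1}\qquad\text{and}\qquad m+\frac{m(m+1)}{l-m},
\]
respectively. So $(\nu_m,\nu_l)$ is non-resonant if and only if neither $m+l+1$ nor $l-m$ divides $m(m+1)$. For each $m$ this excludes only finitely many $l$.

\subsection{A counterexample with polynomial of degree four}
The pair $(\nu_1,\nu_4)=(t-2,\,4t-5)$ is non-resonant. Let $R_1$ and $R_2$ be the pretzel knots with parameters $(3,-3,3)$ and $(9,-9,9)$. Both are ribbon, and their polynomials are $\nu_1\nu_1^*$ and $\nu_4\nu_4^*$. Choose loops $a_1$ and $a_2$ generating their rational Alexander modules, and let $P$ be the pattern $R_1\#R_2$ with an unknotted axis representing $[a_1,a_2]$. Every satellite with this pattern has Alexander polynomial
\[
(t-2)(2t-1)(4t-5)(5t-4).
\]
Consider the connected sums $K_1\#K_2$ with $\Delta_{K_1}(2)\neq0$ and $\Delta_{K_2}(5/4)\neq0$. Since $\rho_0(T_{2,3})=-4/3$, the proof of Theorem \ref{criterion}(a) shows that no non-zero multiple of $P(T_{2,3})$ is topologically concordant to such a sum. In particular, the strong splitting considered in \cite{Livingston} fails in the topological category too. By part (b), no non-zero multiple of the topologically slice knot $P(\Wh(T_{2,11}))$ is smoothly concordant to such a sum.

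\subsection{Remarks on the resonant case}
The pair $(t-2,\,2t-3)$ is resonant, because $2\cdot\frac23=\frac43$ is an Alexander root. For this pair the proof of Proposition \ref{rep} breaks down in two places. The obstruction to lifting the representation need not vanish. In addition, a summand $K_k$ whose polynomial is divisible by $3t-4$ might have image meeting the center $B$, and the two covers would then differ over it. We do not know whether $\G^\lambda+\G^{\lambda'}$ is a proper subgroup of $\G$ for every pair of distinct primes.

\end{document}
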